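\documentclass[11pt]{amsart}

\usepackage{amssymb, amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Asymptotic dimension of convex domains and Teichm\"uller spaces]
{On the asymptotic dimension of convex domains and Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

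In \cite{G}, Gromov defined a large-scale counterpart of the covering dimension. Its finiteness has strong consequences in topology and index theory \cite{Yu}, but its value is seldom easy to find. A survey is given in \cite{BD}.

\begin{definition}[Gromov \cite{G}]
A metric space $X$ satisfies $\asdim X\le m$ if, for every $R>0$, it has a cover by sets of uniformly bounded diameter such that every ball of radius $R$ lies in some member, and no point lies in more than $m+1$ members. The least such $m$, or $\infty$ if there is none, is the {\it asymptotic dimension} of $X$.
\end{definition}

This number is a quasi-isometry invariant, and $\asdim X\le\asdim X'$ whenever $X$ embeds coarsely in $X'$. Computed with the Kobayashi distance $d_\Omega$, it is a biholomorphic invariant of a hyperbolic complex manifold $\Omega$. For a bounded symmetric domain it equals the real dimension, by a theorem of Carlsson and Goldfarb \cite{CG}. A general convex domain is neither homogeneous nor Gromov hyperbolic. Nevertheless we prove, with no assumption on the boundary,

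\begin{theorem}\label{convex}
Every Kobayashi hyperbolic convex domain $\Omega\subset\CC^n$ satisfies $\asdim(\Omega,d_\Omega)=2n$.
\end{theorem}

The same problem has received much attention for the Teichm\"uller space $\cT_{g,p}$ of surfaces of genus $g$ with $p$ punctures, where the Kobayashi distance is the Teichm\"uller distance, and for the mapping class group $\Mod_{g,p}$. Bestvina, Bromberg and Fujiwara \cite{BBF} proved that both have finite asymptotic dimension. The best upper bounds known to us are those of Behrstock, Hagen and Sisto \cite{BHS}, which are quadratic in $3g-3+p$. The standard lower bounds are linear: they are the dimension of $\cT_{g,p}$ and the virtual cohomological dimension $\vcd\Mod_{g,p}$, computed by Harer \cite{H}. Bell and Fujiwara \cite{BF} showed that the latter is attained in genus at most two. This leaves

\begin{question}\label{question}
Do the asymptotic dimensions of $\cT_{g,p}$ and $\Mod_{g,p}$ grow linearly? Are they equal to the lower bounds above?
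\end{question}

The argument for Theorem \ref{convex} answers this completely for the Teichm\"uller space, and up to one unit for the group.

\begin{theorem}\label{teich}
If $3g-3+p\ge1$, then, with the Teichm\"uller distance,
$$
\asdim\cT_{g,p}=6g-6+2p.
$$
Moreover, $\vcd\Mod_{g,p}\le\asdim\Mod_{g,p}\le\vcd\Mod_{g,p}+1$. In particular, $\asdim\Mod_{g,0}$ is $4g-5$ or $4g-4$ for $g\ge2$.
\end{theorem}

Both theorems rest on a principle that converts finiteness into a sharp bound. A metric space is {\it uniformly contractible} if for each $r$ there is $r'$ such that every ball of radius $r$ is contractible in the concentric ball of radius $r'$. A complete Riemannian manifold has {\it bounded geometry} if its injectivity radius has a positive lower bound and its curvature tensor, together with each covariant derivative, is bounded. We write $\cd$ for cohomological dimension over $\ZZ$.

\begin{theorem}\label{general}
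{\rm (1)} A uniformly contractible Riemannian manifold of bounded geometry and of dimension $N\ge1$ has asymptotic dimension $N$ or $\infty$.

{\rm (2)} A finitely generated group $\Gamma$ of finite asymptotic dimension satisfies $\asdim\Gamma\le\cd\Gamma+1$.
\end{theorem}

The closest earlier work is that of Dranishnikov \cite{D}, who showed by obstruction theory that a finite asymptotic dimension is detected by bounded integral cochains. Steps 1 and 5 of Section \ref{sec-lower} are a version of his argument. What has to be supplied is an integral primitive of the obstruction cocycle whose bound does not depend on the scale. We obtain it by comparing the obstruction with a very small real cocycle and then taking integer parts. Rounding real cochains is a familiar device in $\ell^\infty$-cohomology and in quantitative topology; see \cite{Ge, CDMW}.

Section \ref{sec-finite} proves finiteness for convex domains by affine rescaling. Section \ref{sec-lower} shows how to lower the dimension by one, and Section \ref{sec-proofs} completes the proofs. Some consequences are collected in the last section.

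\section{Convex domains have finite asymptotic dimension}\label{sec-finite}

We rescale the domain affinely at each of its points, as in the work of Frankel \cite{F} and of Kim and Zhang \cite{KZ}, and regard the rescalings as a map into the affine group. Let $G$ be the group of complex affine automorphisms of $\CC^n$, with a left-invariant Riemannian distance. Its bounded subsets are exactly the relatively compact ones.

\begin{theorem}\label{finite}
Every Kobayashi hyperbolic convex domain $\Omega\subset\CC^n$ embeds coarsely in $G$. In particular, $\asdim(\Omega,d_\Omega)\le n^2+2n$.
\end{theorem}

\noindent{\bf Proof.} There are three steps. We normalize the Kobayashi metric of the unit disc to be $|v|/(1-|z|^2)$.
\medskip

{\bf Step 1. \it A family of norms}. For $z\in\Omega$ and $v\in\CC^n$ put
\begin{equation}\label{norm}
\|v\|_z=\sup_\ell\frac{|\ell(z+v)-\ell(z)|}{\re\ell(z)},
\end{equation}
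where $\ell$ runs over the complex affine functions with $\re\ell>0$ on $\Omega$. Since $\Omega$ is the intersection of the half-spaces $\{\re\ell>0\}$, we have $\|v\|_z\le1$ if and only if $z+\lambda v\in\Omega$ for all $|\lambda|<1$. As $\Omega$ is open and contains no complex line, $\|\cdot\|_z$ is a norm. It dominates the Kobayashi metric at $z$.

Suppose that $d_\Omega(z,w)\le R$. The Schwarz lemma for the right half-plane gives $|\ell(w)-\ell(z)|\le(e^{2R}-1)\re\ell(z)$, and so $\re\ell(w)\le e^{2R}\re\ell(z)$. Hence
\begin{equation}\label{schwarz}
\|w-z\|_z\le e^{2R}\quad\text{and}\quad\|v\|_z\le e^{2R}\|v\|_w\quad(v\in\CC^n).
\end{equation}

{\bf Step 2. \it Rescaling}. By John's theorem there is a complex linear isomorphism $T_z$ with
$$
|v|\le\|T_zv\|_z\le\sqrt n\,|v|\quad(v\in\CC^n).
$$
Define $A_z\in G$ by $A_z(v)=z+T_zv$. Then
$$
A_z^{-1}A_w(v)=T_z^{-1}(w-z)+T_z^{-1}T_wv.
$$
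If $d_\Omega(z,w)\le R$, then by (\ref{schwarz}) the translation part of this map has length at most $e^{2R}$, and its linear part has norm at most $\sqrt n\,e^{2R}$. The same holds for its inverse $A_w^{-1}A_z$. Thus $A_z^{-1}A_w$ lies in a compact subset of $G$ that depends only on $R$ and $n$.
\medskip

{\bf Step 3. \it The reverse estimate}. Suppose that $A_z^{-1}A_w$ lies in a given compact subset of $G$. Then its translation part and that of its inverse have length at most a constant $c$ depending only on this subset. Hence $\|w-z\|_z$ and $\|w-z\|_w$ are at most $c\sqrt n$. For $u$ on the segment $[z,w]$ we have $\re\ell(u)\ge\min\{\re\ell(z),\re\ell(w)\}$, so (\ref{norm}) gives $\|w-z\|_u\le c\sqrt n$. Integration along the segment yields $d_\Omega(z,w)\le c\sqrt n$.

Therefore $z\mapsto A_z$ is a coarse embedding. By \cite{CG}, the asymptotic dimension of a connected Lie group is the dimension of its quotient by a maximal compact subgroup. For $G$ this is $\dim G/U(n)=n^2+2n$. \hfill$\Box$

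\section{Lowering a finite asymptotic dimension}\label{sec-lower}

We realize a simplicial complex $K$ in the $\ell^1$ space on its vertex set, so that a map $f\colon X\to K$ has barycentric coordinates $f_v$. The {\it carrier} of a point is the smallest simplex containing it. Call $f$ {\it cobounded} if the sets $\{f_v>0\}$ have uniformly bounded diameter. The following description of $\asdim$ is standard \cite{G, BD}.

\begin{lemma}\label{nerve}
{\rm (i)} If $\asdim X\le m$, then for each $\eta>0$ there is a cobounded $\eta$-Lipschitz map from $X$ to a complex of dimension at most $m$.

{\rm (ii)} Suppose that for each $R$ there is a cobounded map $\Phi$ from $X$ to a complex of dimension at most $k$, with $\|\Phi(x)-\Phi(y)\|_1<1/(k+1)$ whenever $d(x,y)\le R$. Then $\asdim X\le k$.
\end{lemma}

\noindent{\bf Proof.} For (i), take a cover as in the definition and divide the functions $\min\{R,\dist(\cdot,X\setminus U)\}$ by their sum, which is at least $R$. This gives a $4(m+1)/R$-Lipschitz map to the nerve. For (ii), use the cover by the sets $\{\Phi_v>0\}$. At each point some coordinate is at least $1/(k+1)$, and it stays positive on the ball of radius $R$ about that point. \hfill$\Box$
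\medskip

For a metric space $X$, let $C_j=C_j(X)$ be the free abelian group on the tuples $\bx=(x_0,\dots,x_j)\in X^{j+1}$, with the usual boundary $\partial$. The {\it norm} of a chain is the sum of the absolute values of its coefficients. A tuple is {\it $D$-small} if its diameter is at most $D$. Cochains are homomorphisms $C_j\to\RR$, and composition is written by juxtaposition; thus $\delta e=e\partial$. A cochain is {\it carried by} $B\subset X$ if it vanishes on every tuple with an entry outside $B$.

A homomorphism $H\colon C_j\to C_{j'}$ is {\it controlled} if for each $D$ there is $E$ such that, for every $D$-small tuple $\bx$, the chain $H\bx$ has norm at most $E$ and involves only points within distance $E$ of $x_0$.

\begin{definition}\label{rounding}
Let $k\ge1$. We say that $X$ {\it admits rounding in degree $k$} if there are controlled homomorphisms $H\colon C_j\to C_{j+1}$, $j\ge0$, such that $P:=I-\partial H-H\partial$ has the following properties.
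\begin{itemize}
\item[(a)] $P=0$ on $C_{k+1}$.
\item[(b)] For each $D$ there is $S\ge0$ such that, for every $B\subset X$ and every real $k$-cochain $e$ carried by $B$, there are an integral $k$-cocycle $\zeta$ and a real $(k-1)$-cochain $a$ with
$$
|eP-\zeta-\delta a|\le1\quad\text{on $D$-small tuples},
$$
where $\zeta$ and $a$ vanish on each $D$-small tuple whose entries are all at distance greater than $S$ from $B$.
\end{itemize}
\end{definition}

If $P$ also vanishes on $C_k$, then (b) holds with $\zeta=0$ and $a=0$. The result of this section is

\begin{theorem}\label{lower}
If $X$ admits rounding in degree $k$ and $\asdim X\le k+1$, then $\asdim X\le k$.
\end{theorem}

\noindent{\bf Proof.} Put $m=k+1$ and fix $R>0$. We construct a map as in Lemma \ref{nerve}(ii) in six steps.
\medskip

{\bf Step 1. \it A finite list of models}. Let $\Delta^j$ be the standard simplex, oriented by the order of its vertices. Then $\partial\Delta^m$ is an oriented $k$-sphere.

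For each simplicial map $Q\colon\Delta^k\to\partial\Delta^m$ and each integer $b$ with $|b|\le2m+2$, fix a continuous map $Q_b\colon\Delta^k\to\partial\Delta^m$ that agrees with $Q$ on $\partial\Delta^k$, and for which the singular cycle $Q_b-Q$ represents $-b$ times the fundamental class. We take $Q_0=Q$.

Now let $Q\colon\Delta^m\to\Delta^m$ be simplicial, and let $b_0,\dots,b_m$ be integers in the same range. Modify $Q$ on the $i$-th face of $\Delta^m$ according to $b_i$, as just described. The resulting self-map of $\partial\Delta^m$ has degree
\begin{equation}\label{degree}
\deg(Q|_{\partial\Delta^m})-\sum_{i=0}^m(-1)^ib_i.
\end{equation}
Whenever this is zero, fix a continuous extension $\Delta^m\to\partial\Delta^m$; one exists by Hopf's theorem.

We have chosen finitely many maps, which we call the {\it models}. So there is $t\in(0,\frac1{2m})$, depending only on $m$, such that every model sends points at distance at most $t$ to points at distance less than $\frac1{2m}$. Simplicial maps do the same, since they are $1$-Lipschitz.
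\medskip

{\bf Step 2. \it Two scales}. By Lemma \ref{nerve}(i) there is a cobounded $(t/R)$-Lipschitz map $\psi\colon X\to L$ with $\dim L\le m$. We may assume that each simplex of $L$ is a face of the carrier of some $\psi(x)$. For each vertex $v$ of $L$ choose $x_v$ with $\psi_v(x_v)>0$, and order the vertices of $L$. Every simplex of $L$ then determines a tuple in $X$, compatibly with $\partial$. By coboundedness there is $D$ such that all these tuples are $D$-small, and $d(x,x_v)\le D$ whenever $\psi_v(x)>0$.

Take $S$ for this $D$ from Definition \ref{rounding}. Take $E\ge\max\{D,1\}$ that controls $H$ on $D$-small tuples in all degrees up to $m$. Put $s=\frac1{4(m+1)}$ and choose $\eta>0$ with
\begin{equation}\label{eta}
8\eta E^2\le1,\qquad\eta(S+2E)<s.
\end{equation}
Use Lemma \ref{nerve}(i) again to get a cobounded $\eta$-Lipschitz map $f\colon X\to K$ with $\dim K\le m$.

Let $q(x)$ be a vertex of $K$ at which $f(x)$ has its largest coordinate. Then
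\begin{equation}\label{largest}
f_{q(x)}(x)\ge4s,\quad\text{and hence}\quad f_{q(x)}(y)>3s\ \text{ if }d(x,y)\le D.
\end{equation}
So $q$ sends all the entries of a $D$-small tuple $\bx$ into the carrier of $f(x_0)$. It follows that $v\mapsto q(x_v)$ defines a simplicial map $Q\colon L\to K$. We shall move $Q$ off the $m$-simplices of $K$ using only the models.
\medskip

{\bf Step 3. \it The obstruction is cohomologous to a small cocycle}. Fix an $m$-simplex $\sigma$ of $K$, with ordered vertices $w_0,\dots,w_m$. The function $\mu=\min_jf_{w_j}$ is $\eta$-Lipschitz. Put
$$
U_\sigma=\{\mu>0\},\qquad B_\sigma=\{\mu>s\}.
$$
Since $\dim K\le m$, the set $U_\sigma$ is the preimage of the interior of $\sigma$. In particular these sets are disjoint for different $\sigma$.

On $U_\sigma$ we regard $q(x)$ as a standard basis vector of $\RR^{m+1}$, and define a second probability vector $\pi(x)\in\RR^{m+1}$ by
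$$
\pi_j(x)=\frac{(f_{w_j}(x)-2s)_+}{\sum_{i=0}^m(f_{w_i}(x)-2s)_+}.
$$
The denominator is at least $1/2$, so $\pi$ is $4\eta$-Lipschitz for the $\ell^1$ norm. For tuples with all entries in $B_\sigma$ put
\begin{align*}
c(x_0,\dots,x_m)&=\det\big(q(x_0),\dots,q(x_m)\big),\\
\tilde c(x_0,\dots,x_m)&=\det\big(\pi(x_0),\dots,\pi(x_m)\big),\\
e(x_0,\dots,x_k)&=\sum_{i=0}^k(-1)^i\det\big(\pi(x_0),\dots,\pi(x_i),q(x_i),\dots,q(x_k)\big),
\end{align*}
and let the three cochains vanish on all other tuples. We claim that
\begin{equation}\label{identities}
\delta c=0,\quad c=\tilde c+\delta e,\quad|e|\le m,\quad|\tilde c|\le8\eta E
\quad\text{on $2E$-small tuples}.
\end{equation}

The absolute value of a determinant is at most the product of the $\ell^1$ norms of its columns. This gives the bound on $e$. It also gives the bound on $\tilde c$, once the first column is subtracted from the second.

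For the two identities, observe first that the determinant formulas are valid for every $2E$-small tuple in $U_\sigma$. Indeed, suppose that one entry lies outside $B_\sigma$. By (\ref{eta}) there is $j$ with $f_{w_j}<2s$ at all the entries. The $j$-th coordinates of $\pi$ and $q$ then vanish at all the entries, and each determinant has a zero row.

Next, $\det$ is a cocycle on tuples of probability vectors. To see this, adjoin a row of ones to $m+2$ such columns and expand the resulting singular matrix along that row. The prism operator
$$
\Pi(x_0,\dots,x_j)=\sum_{i=0}^j(-1)^i\big(\pi(x_0),\dots,\pi(x_i),q(x_i),\dots,q(x_j)\big)
$$
satisfies $\partial\Pi+\Pi\partial=q_\#-\pi_\#$, and $e=\det\circ\,\Pi$. So the identities hold for $2E$-small tuples in $U_\sigma$. A $2E$-small tuple that is not contained in $U_\sigma$ has no entry in $B_\sigma$, by (\ref{eta}), and for it all terms vanish. This proves (\ref{identities}).
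\medskip

{\bf Step 4. \it An integral primitive with a universal bound}. If $\bx$ is $D$-small and of degree at most $m$, then $H\bx$ consists of $2E$-small tuples, to which (\ref{identities}) applies. Since $P=0$ on $C_m$, we obtain
\begin{equation}\label{primitive}
c=c\,\partial H+cH\partial=\delta(cH)
\end{equation}
on $D$-small tuples of degree $m$. On $D$-small tuples of degree $k$,
\begin{equation}\label{expand}
cH=\tilde cH+e\,\partial H=\tilde cH+e-eP-\delta(eH).
\end{equation}

Take $\zeta$ and $a$ from Definition \ref{rounding}(b) for $e$ and $B_\sigma$. Put $u=eH+a$, a real $(k-1)$-cochain, and let $\lfloor u\rfloor$ be obtained by taking the integer part of its value on each tuple. Define the integral $k$-cochain
$$
b_\sigma=cH+\zeta+\delta\lfloor u\rfloor.
$$
By (\ref{expand}), on $D$-small tuples,
$$
b_\sigma=\tilde cH+e-(eP-\zeta-\delta a)-\delta(u-\lfloor u\rfloor).
$$
The four terms have absolute value at most $8\eta E^2\le1$, $m$, $1$ and $m$, respectively. Together with (\ref{primitive}), this gives
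\begin{equation}\label{key}
\delta b_\sigma=c\quad\text{and}\quad|b_\sigma|\le2m+2\quad\text{on $D$-small tuples}.
\end{equation}
The bound does not involve $D$, which is why the models could be chosen before the scales.

We also need to locate $b_\sigma$. If $\bx$ is $D$-small and $b_\sigma(\bx)\ne0$, then $cH$ or $\zeta$ is nonzero on $\bx$, or $eH$ or $a$ is nonzero on a face of $\bx$. So some entry of $\bx$ is within $\max\{E,S\}$ of $B_\sigma$. Since $\max\{E,S\}+D\le S+2E$, it follows from (\ref{eta}) that
\begin{equation}\label{support}
\text{every $D$-small tuple containing $\bx$ lies in $U_\sigma$.}
\end{equation}

{\bf Step 5. \it Moving off the top simplices}. Let $L_\sigma$ be the full subcomplex of $L$ on the vertices $v$ with $x_v\in U_\sigma$. These subcomplexes are pairwise disjoint, and $Q(L_\sigma)\subset\sigma$. By Step 2 we may evaluate $b_\sigma$ and $c$ on the simplices of $L$. We define a map $F$ from $L$ to the $k$-skeleton $K^{(k)}$.

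On the $(k-1)$-skeleton of $L$ put $F=Q$. On a $k$-simplex $\tau$ of $L_\sigma$, let $F\colon\tau\to\partial\sigma$ be the model attached to $Q|_\tau$ and $b_\sigma(\tau)$, which is available by (\ref{key}). On the other $k$-simplices put $F=Q$.

Let $\rho$ be an $m$-simplex of $L$. Suppose first that $\rho$ belongs to some $L_\sigma$. The map $Q\colon\partial\rho\to\partial\sigma$ has degree $c(\rho)$, by the determinant formula. By (\ref{degree}) and (\ref{key}), the map $F\colon\partial\rho\to\partial\sigma$ has degree $c(\rho)-\delta b_\sigma(\rho)=0$. We extend it over $\rho$ by the corresponding model.

Suppose next that $\rho$ belongs to no $L_\sigma$. By (\ref{support}), every $b_\sigma$ vanishes on the faces of $\rho$, so $F=Q$ on $\partial\rho$. Moreover, $Q$ cannot map $\rho$ onto an $m$-simplex $\sigma$, because (\ref{largest}) would then place $\rho$ in $L_\sigma$. Hence $Q(\rho)\subset K^{(k)}$, and we put $F=Q$ on $\rho$.
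\medskip

{\bf Step 6. \it Conclusion}. Put $\Phi=F\circ\psi\colon X\to K^{(k)}$.

Let $d(x,y)\le R$, so that $\|\psi(x)-\psi(y)\|_1\le t$. Normalize the coordinatewise minimum of $\psi(x)$ and $\psi(y)$ to have sum one. The resulting point lies in the carriers of both $\psi(x)$ and $\psi(y)$, at distance at most $t$ from each. On every simplex $F$ is either simplicial or a model. So Step 1 gives $\|\Phi(x)-\Phi(y)\|_1<1/m$.

Finally, let $\Phi_w(x)>0$, and let $\rho$ be the carrier of $\psi(x)$. Either $w$ is a vertex of $Q(\rho)$, or $\rho$ belongs to some $L_\sigma$ and $w$ is a vertex of $\sigma$. In both cases $f_w(x_v)>0$ for some vertex $v$ of $\rho$. Thus $\{\Phi_w>0\}$ lies in the $D$-neighborhood of $\{f_w>0\}$, and $\Phi$ is cobounded. Lemma \ref{nerve}(ii) completes the proof. \hfill$\Box$

\section{Asymptotic dimension of manifolds and groups}\label{sec-proofs}

We now prove the three theorems of the introduction, in six steps.
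\medskip

{\bf Step 1. \it Proof of Theorem \ref{general}(2)}. Let $d=\cd\Gamma<\infty$, and give $\Gamma$ a left-invariant word metric. The complex $C_*(\Gamma)$ is the standard free resolution of $\ZZ$ over $\ZZ\Gamma$. It is equivariantly chain homotopy equivalent to a projective resolution of length $d$. Hence there is an equivariant $H$ such that $P=I-\partial H-H\partial$ vanishes in all degrees greater than $d$. In each degree the $D$-small tuples form finitely many orbits, so $H$ is controlled.

Thus $\Gamma$ admits rounding in every degree $k\ge d+1$. If $\asdim\Gamma$ were finite and at least $d+2$, Theorem \ref{lower} with $k=\asdim\Gamma-1$ would give a contradiction.
\medskip

{\bf Step 2. \it A controlled homotopy for manifolds}. Let $M$ be as in Theorem \ref{general}(1). Being contractible, it is connected and noncompact. We use the following triangulation theorem: a manifold of bounded geometry is homeomorphic, by a quasi-isometry, to a simplicial complex $Y$ with a bounded number of simplices at each vertex, equipped with its standard path metric (\cite{A}; see also \cite{BDG}). Here $Y$ is uniformly contractible. Let $X$ be its vertex set with the edge-path distance, so that $\asdim X=\asdim M$.

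Let $C_*^\Delta(Y)$ be the oriented simplicial chain complex. We construct a chain map $\alpha\colon C_*(X)\to C_*^\Delta(Y)$ that is the identity in degree zero and is controlled in the same sense as before. Suppose that it is defined below degree $j$, and let $\bx$ be a tuple of degree $j$ and diameter $D$. Then $\alpha\partial\bx$ is a reduced cycle, whose norm and whose distance from $x_0$ are bounded in terms of $D$ and $j$. By uniform contractibility it bounds in the subcomplex spanned by a ball about $x_0$, of radius depending only on $D$ and $j$. Let $\alpha\bx$ be a filling of least norm there. Only finitely many isomorphism types of such subcomplexes with such a cycle occur, so this norm is bounded in terms of $D$ and $j$ as well.

An ordering of $X$ gives a chain map $\beta\colon C_*^\Delta(Y)\to C_*(X)$. Put $P=\beta\alpha$. Define $H=0$ in degree zero and, inductively,
$$
H\bx=x_0*(\bx-P\bx-H\partial\bx),
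$$
where $x_0*$ inserts $x_0$ at the front of each tuple. By induction the chain in parentheses is a cycle, so $\partial H+H\partial=I-P$, and $H$ is controlled. Since $P$ vanishes in degrees greater than $N$, the space $X$ admits rounding in every degree $k>N$.
\medskip

{\bf Step 3. \it Rounding in the top degree}. We verify Definition \ref{rounding}(b) for $k=N$. Given $D$, choose an integer $r\ge1$ that controls $\alpha$ on $D$-small tuples in degrees $N-1$ and $N$.

Each $(N-1)$-simplex of $Y$ is a face of exactly two $N$-simplices. The resulting dual graph, whose vertices are the $N$-simplices, is connected and infinite. In this graph choose a maximal set of {\it roots} at mutual distances greater than $2r$. Join every other vertex to one neighbor that is closer to the set of roots. This partitions the $N$-simplices into finite rooted trees of depth at most $2r$. Each tree contains the ball of radius $r$ about its root, and so has more than $r$ vertices. Orient the simplices of each tree coherently across the edges of that tree.

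Let $e$ be a real $N$-cochain carried by $B$, and put $\theta=e\beta$. For a tree $T$, let $\theta_T$ be the sum of the values of $\theta$ on its simplices, and let $|T|$ be their number. Define simplicial $N$-cochains $\zeta_0$ and $\omega$ as follows. The cochain $\zeta_0$ equals $\lfloor\theta_T\rfloor$ on the root of $T$ and zero on its other simplices, while
$$
\omega=\frac{\theta_T-\lfloor\theta_T\rfloor}{|T|}\quad\text{on every simplex of }T.
$$
Then $|\omega|\le1/r$, and $\theta-\zeta_0-\omega$ has sum zero on each tree. A function of sum zero on a finite tree is the divergence of a flow along its edges. Hence
$$
\theta=\zeta_0+\omega+\delta a_0
$$
for a real $(N-1)$-cochain $a_0$ supported on the faces dual to the edges of the trees. All three terms vanish on any tree where $\theta$ does, and so does $a_0$. Consequently $\zeta_0$ and $a_0$ are supported within distance $4r+1$ of $B$.

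Put $\zeta=\zeta_0\alpha$ and $a=a_0\alpha$. Since $Y$ has no $(N+1)$-simplices, $\zeta$ is an integral cocycle. On $D$-small tuples we have $|eP-\zeta-\delta a|=|\omega\alpha|\le1$. The vanishing condition holds with $S=5r+1$.

So $X$ admits rounding in every degree $k\ge N$. By Theorem \ref{lower}, if $\asdim M$ is finite then it is at most $N$.
\medskip

{\bf Step 4. \it The lower bound}. This step is well known \cite{G, D}, and we recall the argument. Let $Y$ be any uniformly contractible simplicial complex with a bounded number of simplices at each vertex, and suppose that $H_c^d(Y;\ZZ)\ne0$ with $d\ge1$. We claim that $\asdim Y\ge d$.

Otherwise there is a cobounded $\frac1{2d}$-Lipschitz map $\psi$ from the vertex set of $Y$ to a complex $L$ of dimension less than $d$. Discard the simplices of $L$ that are not faces of carriers; then $L$ is locally finite. Taking a largest coordinate of $\psi$ defines a proper simplicial map $Q\colon Y\to L$. Send each vertex $v$ of $L$ to a point of $\{\psi_v>0\}$. By uniform contractibility this extends, skeleton by skeleton, to a proper map $h\colon L\to Y$ under which simplices have uniformly bounded images. In the same way $hQ$ is homotopic to the identity by a homotopy with uniformly bounded tracks, which is proper. So the identity of $H_c^d(Y;\ZZ)$ factors through $H_c^d(L;\ZZ)=0$, a contradiction.

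A contractible $N$-manifold has $H_c^N=\ZZ$. This completes the proof of Theorem \ref{general}. \hfill$\Box$
\medskip

{\bf Step 5. \it Proof of Theorem \ref{convex}}. A complex $n$-manifold $\Omega$ is {\it uniformly squeezing} if there is $r>0$ such that each $z\in\Omega$ admits an injective holomorphic map $\varphi$ into the unit ball $\BB^n$ with $\varphi(z)=0$ and $r\BB^n\subset\varphi(\Omega)$. The Bergman metric of such a manifold is complete, has bounded geometry, and is bi-Lipschitz equivalent to the Kobayashi metric; see Liu--Sun--Yau \cite{LSY} and Yeung \cite{Y}.

For convenience we recall why. The Bergman kernel of $\varphi(\Omega)$ is uniformly bounded on $\frac r2\BB^n\times\frac r2\BB^n$, and uniformly bounded below on the diagonal. Cauchy's estimates then bound all derivatives of the Bergman metric on $\frac r4\BB^n$. This metric dominates the Carath\'eodory metric, and hence the Euclidean one. These bounds give completeness and bounded geometry. At the origin the Kobayashi length of a vector $v$ lies between $|v|$ and $|v|/r$, which gives the equivalence.

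Uniform contractibility is a bi-Lipschitz invariant. So Theorem \ref{general}(1) yields the following statement.
\begin{itemize}
\item[($*$)] {\it A uniformly squeezing complex $n$-manifold with contractible Kobayashi balls has asymptotic dimension $2n$ or $\infty$.}
\end{itemize}

Every Kobayashi hyperbolic convex domain $\Omega$ is uniformly squeezing, by Kim and Zhang \cite[Theorem 2.1]{KZ}; see also \cite{F}. The maps $w\mapsto z+\lambda(w-z)$, $0\le\lambda\le1$, are holomorphic self-maps of $\Omega$ fixing $z$, so they contract each Kobayashi ball about $z$ within itself. Theorem \ref{finite} excludes the value $\infty$ in ($*$). \hfill$\Box$
\medskip

{\bf Step 6. \it Proof of Theorem \ref{teich}}. The space $\cT_{g,p}$ has complex dimension $3g-3+p$, and the Bers embeddings make it uniformly squeezing \cite{LSY, Y}. Its Kobayashi distance is the Teichm\"uller distance, by Royden's theorem, and its open balls are cells, by Teichm\"uller's theorem; see \cite{Ga} for both. Its asymptotic dimension is finite by \cite{BBF}. So ($*$) gives $\asdim\cT_{g,p}=6g-6+2p$.

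The group $\Mod_{g,p}$ has a subgroup $\Gamma$ of finite index with a finite classifying complex \cite{H}. Put $d=\cd\Gamma=\vcd\Mod_{g,p}$. The number $\asdim\Gamma=\asdim\Mod_{g,p}$ is finite by \cite{BBF}, so it is at most $d+1$ by Theorem \ref{general}(2). The universal cover $Y$ of a finite simplicial classifying complex is uniformly contractible and quasi-isometric to $\Gamma$. Moreover $H_c^d(Y;\ZZ)=H^d(\Gamma;\ZZ\Gamma)\ne0$; see \cite[Chapter VIII]{B}. Step 4 gives $\asdim\Gamma\ge d$. For closed surfaces of genus $g\ge2$ one has $d=4g-5$ by \cite{H}. \hfill$\Box$

\section{Remarks}

\subsection{On aspherical manifolds}
Gromov asked whether the fundamental group of a closed aspherical $N$-manifold has asymptotic dimension $N$, or at least finite asymptotic dimension. Sapir \cite{S} constructed examples where it is infinite. Applied to the universal cover of a smooth closed aspherical manifold, Theorem \ref{general}(1) shows that this is the only way in which the equality can fail. His examples also show that the value $\infty$ cannot be omitted from that theorem.

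\subsection{On the remaining unit for mapping class groups}
We have not decided between the two values for $\asdim\Mod_{g,p}$ in Theorem \ref{teich}, so this part of Question \ref{question} is left open for $g\ge3$. For manifolds the last unit is removed in Step 3 of Section \ref{sec-proofs}, where fractional parts are spread over large trees of top simplices. That step needs each face of codimension one to lie in exactly two top simplices. A classifying complex of minimal dimension need not have this property.

\subsection{On other invariant metrics}
On a uniformly squeezing manifold the Carath\'eodory, Kobayashi, Bergman and K\"ahler--Einstein metrics are bi-Lipschitz equivalent \cite{LSY, Y}. Hence Theorem \ref{convex} and the first assertion of Theorem \ref{teich} hold for the path distance of each of them. Also, a discrete group of automorphisms of a hyperbolic convex domain in $\CC^n$ acts properly by isometries. If it is finitely generated, an orbit map is a coarse embedding, and so its asymptotic dimension is at most $2n$.

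\end{document}
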